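# Schur and Bogomolov multipliers of nearly cubic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every large power $q$ of $p$, we construct a finite $p$-group of exponent $q$ whose Bogomolov multiplier, and hence Schur multiplier, has exponent at least $q^{3-o(1)}$. For every prime, this disproves the conjectures $\exp M(G)\mid(\exp G)^2$, $\exp M(G)\mid p\exp G$ and $\exp B_0(G)\mid\exp G$.

## 1. Introduction

Let $G$ be a finite group and $M(G)=H_2(G,\mathbb Z)$ its Schur multiplier. The Bogomolov multiplier $B_0(G)$ is the quotient of $M(G)$ by the classes of commuting pairs. Its dual is the unramified Brauer group of $\mathbb C(V)^G$ for a faithful representation $V$, which obstructs Noether's problem [3].

Jezernik and Moravec [6] bounded $\exp B_0(G)$ in terms of the commuting probability of $G$. They deduced that $\exp M(G)\le C(\epsilon)\exp G$ when this probability exceeds $\epsilon$. We study how large these exponents can be without such a hypothesis.

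**Previous results.** The conjecture $\exp M(G)\mid\exp G$, attributed to Schur, was refuted by computer in exponent 4 by Bayes, Kautsky and Wamsley [2], and in exponents 5 and 9 by Vaughan-Lee [11]. All the counterexamples recorded in [12] have $\exp M(G)=p\exp G$, although [12] gives evidence for an example with ratio 4. Moravec [8] used the solution of the restricted Burnside problem to bound $\exp M(G)$ by some function of $\exp G$. Three conjectures have replaced Schur's:

1. $\exp M(G)\mid(\exp G)^2$ (Moravec [9, Conjecture 1.3]);
2. $\exp B_0(G)\mid\exp G$ (Moravec [9, Conjecture 1.3]);
3. $\exp M(G)\mid p\exp G$ for $p$-groups (Antony, Komma and Thomas [1]; see [10, Conjecture 3]).

Each of (2) and (3) implies (1). Many special cases are known [10]. Most recently, for odd $p$, Xing and Zheng [13] proved Schur's divisibility in class at most $2p-2$, and (2) in class at most $2p-1$. To my knowledge, no counterexample to any of the three was known, nor was $\exp M(G)/\exp G$ known to be unbounded for a fixed prime.

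**Theorem.** *Let $p$ be a prime and $\varepsilon>0$. For every sufficiently large power $q$ of $p$ there is a finite $p$-group $G$ of exponent $q$ with*
$$\exp M(G)\ \ge\ \exp B_0(G)\ \ge\ q^{\,3-\varepsilon}.$$

Thus all three conjectures fail for every prime. A Schur cover of $G$, or a commutativity preserving cover in the sense of [6], is a finite $p$-group $H$ with $\exp(H/Z(H))\le q$ and $\exp H'\ge q^{3-\varepsilon}$. I do not know whether the constant 3 is optimal.

**Outline.** We represent a homology class by a surface and repeatedly enlarge a finite quotient of the surface group. Each step multiplies the order of the class by $p^3$. It multiplies the orders of elements that already have large order only by $p$, because the relevant powers of these elements act as rotations of order $p$. All other elements have order bounded independently of the initial group, so this uniformity is tracked throughout.

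The step requires a cup product in $H^5(G,\mathbb F_p)$ to vanish. The main point is that the step reproduces this condition, so it can be iterated. We use standard group cohomology [4, 5] and the Lazard correspondence [7], and no computer calculation.

## 2. Stages

Fix $p$ and a primitive $p$th root of unity $\zeta$. Put $O=\mathbb Z_p[\zeta]$ and $\varpi=\zeta-1$, so that $pO=\varpi^{p-1}O$.

A *surface group* is $\pi=F/\langle\!\langle r\rangle\!\rangle$, with $F$ free on $a_1,b_1,\dots,a_g,b_g$, $g\ge2$, and $r=\prod[a_i,b_i]$. For $U\le\pi$ of finite index and a $U$-module $N$, let $C^i(U,N)$ be the $U$-equivariant cochains on the Cayley complex of $\pi$. We write $d$ for the differential, $Z^i$ for cocycles and $B^i$ for coboundaries.

For a 1-cochain $c$ and $y\in F$, let $c(y)$ be the sum of $c$ along the path $y$ starting at the vertex $1$. By Poincaré duality $H^2(U,N)=N_U$, and restriction corresponds to transfer.

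Let $R\lhd\pi$ have finite quotient $G$, and let $\tilde R$ be its preimage in $F$. For a $\pi$-module $N$, the $G$-module $C^i(R,N)$ is induced from the trivial subgroup, and its invariants are $C^i(\pi,N)$.

An $F$-invariant homomorphism from $\tilde R$ to an abelian group defines a class in $H^2(G,-)$, and every class with trivial coefficients arises this way. Up to sign, the value of the homomorphism at $r$ is the value of the class on the surface. For invariant $\chi:\tilde R\to\mathbb F_p$ we call this class $e(\chi)$. For invariant $\lambda:\tilde R\to\mathbb Q_p/\mathbb Z_p$ we write $\alpha(\lambda)\in H^3(G,\mathbb Z_p)$ for the Bockstein of its class. The order of $\lambda(r)$ divides $\exp M(G)$.

Put $H=\operatorname{Hom}(\tilde R,\mathbb Z_p)$. Dimension shifting along
$$0\to\mathbb Z_p\to C^0(R,\mathbb Z_p)\to C^1(R,\mathbb Z_p)\to H\to0$$
identifies $e(\chi)$ with $\chi$, up to sign. It likewise identifies $\alpha(\lambda)$ with the cocycle $\delta\lambda':g\mapsto g\lambda'-\lambda'$, where $\lambda':\tilde R\to\mathbb Q_p$ lifts $\lambda$. Hence
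$$\delta\lambda'\otimes\chi=0\ \text{ in }H^1(G,H/p\otimes H/p)\quad\Longrightarrow\quad\alpha(\lambda)\cup e(\chi)=0.\tag{2.1}$$

**Definition.** A *stage of depth* $h_0\ge1$ consists of:

- a homomorphism with dense image from a surface group $\pi$ to a pro-$p$ group $\Gamma$;
- open normal subgroups $K_0<K$ of $\Gamma$, for which we put $\Gamma_h=\Gamma/K_0^{p^h}$;
- invariant homomorphisms $\lambda,\chi$ as above on $\ker(F\to\Gamma_{h_0})$.

Elements of $K\setminus K_0$ are called *rotations*. We require the following.

- **(A1)** $K_0\ne1$ is torsion-free and nilpotent of class less than $p$, $|K:K_0|=p$, and every rotation has order $p$.
- **(A2)** If $x\in\Gamma$ and $x^p\in K_0^p$, then $x\in K$.
- **(A3)** $\chi(r)=0$, and $\chi(y^p)\ne0$ whenever $y\in F$ maps to a rotation.
- **(A4)** $\alpha(\lambda)\cup e(\chi)=0$ in $H^5(\Gamma_{h_0},\mathbb F_p)$.

Given a stage, add one handle to the surface. Send its two generators trivially to $\Gamma$ and to a basis of $E=\mathbb Z_p^2$. Send the old generators trivially to $E$. Pull back $\lambda$ and $\chi$, which does not change $\lambda(r)$, and keep the letters $\pi,F,r$. For $h\ge h_0$ put
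$$G_h=\Gamma_h\times E/p^hE,\qquad R_h=\ker(\pi\to G_h),\qquad \hat G_h=\pi/\ker(\chi|_{R_h}).$$
Then $\hat G_h$ is the direct product of $E/p^hE$ and a central extension of $\Gamma_h$ by $T=\mathbb F_p$.

We call this the *tower* of the stage, and $h$ the *level*. A tower can be formed in the same way from a constant sequence $\Gamma_h=G'$ of finite $p$-quotients of $\pi$ and a nonzero invariant $\chi$ with $\chi(r)=0$.

*Bounded* will mean bounded in terms of $p$ and $h_0$ only.

**Proposition 2.1.** *For every stage of depth $h_0$ there are a bounded level $h$ and a stage $(\Gamma^+,K^+,K_0^+,\lambda^+,\chi^+)$ of bounded depth, on the enlarged surface group, with the following properties. The groups $K^+$ and $K_0^+$ are the closures of the images of $R_h$ and $\ker(\chi|_{R_h})$, and*
$$\Gamma^+/K_0^+=\hat G_h,\qquad p^3\lambda^+(r)=\lambda(r).$$

Sections 3–5 prove this proposition.

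## 3. The twisted cover

In this section the tower may be of either kind. We usually omit the level from the notation.

For an $O$-lattice $V$, let $D^jV$ be the lattice of symmetric tensors in $V^{\otimes j}$. A homogeneous polynomial map of degree $j$ on $V$ with integral coefficients is the same as a linear map on $D^jV$. We specify such maps by their values on $v^{\otimes j}$.

### Polynomial cochains

Let $O_\zeta$ be $O$ with $R$ acting through $\zeta^\chi$. Write $C^i_\zeta=C^i(R,O_\zeta)$, and similarly $Z^i_\zeta$ and $B^i_\zeta$. The group $\pi$ acts on these lattices by translation, and $R$ acts by the scalar $\zeta^{-\chi}$. Put
$$\mathcal W=\{W:\pi\to O\mid dW\in Z^1_\zeta\}.$$
Thus $W(yg)=\zeta^{\chi(y)}W(g)+u(y)$ for $y\in R$, where $u:R\to O_\zeta$ is a crossed homomorphism. Every such $u$ occurs. The lattice $\mathcal W$ contains the constants $O$ and also $C^0_\zeta$.

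Let $\mathcal P$ be the symmetric algebra of $\mathcal W$, with the constant function $1$ identified with the unit. Let $\mathcal P_j$ be its part of degree at most $j$. Define the $\pi$-modules
$$\mathcal M=O+p\mathcal P_{p-1},\qquad \mathcal I=\mathcal M\cap\bigl(C^0_\zeta\cdot\mathcal P[1/p]\bigr).$$
On the degree $j$ quotient of $\mathcal M$, the group $R$ acts by $\zeta^{-j\chi}$.

Choose $y_0\in R$ with $\chi(y_0)=1$. The rule $W\mapsto(W(y_0)-\zeta W(1))/(1-\zeta)$ extends multiplicatively to $\mathcal P$. It restricts to an $O$-linear map
$$\mathrm{ev}:\mathcal M\to O,\qquad \mathrm{ev}(1)=1,\quad \mathrm{ev}(\mathcal I)=0.\tag{3.1}$$
In particular $\mathcal I$ embeds in $\mathcal M/O$.

For $w=dW\in Z^1_\zeta$, the $\mathcal P$-valued 0-cochain $v\mapsto(W(v)-W)^p$ depends only on $w$ and is $R$-equivariant. By the binomial theorem its coboundary has values in $\mathcal M$. This defines a $G$-map
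$$\nu:D^pZ^1_\zeta\to Z:=Z^1(R,\mathcal M).$$
Put
$$P=C^0(R,O)\oplus D^pZ^1_\zeta\oplus Z^1(R,\mathcal I),\qquad P\to Z,\quad(a,w,i)\mapsto da-\nu(w)+i,$$
and
$$L=Z/\operatorname{im}P\ \subset\ L^\sharp=C^1(R,\mathcal M)/\operatorname{im}P.$$

**Lemma 3.1.** *Let $U$ be a surface group and $\chi:U\to\mathbb F_p$ a nonzero character. A character $a:U\to\mathbb F_p$ with $\chi\cup a=0$ lifts to a crossed homomorphism $U\to O_\zeta$. In particular:*

*(a) every character $R_h\to\mathbb F_p$ lifts after restriction to $R_{h+1}$;*

*(b) there are $k\in\ker(\chi|_R)$ and $W\in\mathcal W$ with $W(k)-W(1)$ a unit.*

*Proof.* The obstruction lies in $H^2(U,O_\zeta)=O/\varpi$, which maps isomorphically to $H^2(U,\mathbb F_p)$. Its image is $\pm\chi\cup a$. For $p=2$ we use here that the ordinary Bockstein vanishes on an orientable surface.

For (a), restriction to a subgroup of index divisible by $p$ kills $H^2(U,\mathbb F_p)$. For (b), lift a character in $\chi^\perp$ that is not a multiple of $\chi$. ∎

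### The cover

The group $R$ acts linearly on $\mathcal W$. For each $c\in Z^1(R,\mathcal M/O)$ it also acts affinely on $\mathcal M/O$, by $m\mapsto ym+c(y)$. These actions are unipotent modulo $\varpi$, so they extend to the closure of $R$ in the pro-$p$ completion of $\pi$.

Their common kernel is normal in that completion. This follows from the formula
$$(gc)(y)=g\bigl(c(g^{-1}yg)+(g^{-1}yg-1)\,c(g^{-1})\bigr)\qquad(g\in F,\ y\in\tilde R),\tag{3.2}$$
which holds for all $R$-equivariant 1-cochains.

Let $\Gamma^+$ be the quotient of the completion by this kernel. Let $K^+$ and $K_0^+$ be the closures of the images of $R$ and $\ker\chi$. The action on $\mathcal W/O$ shows that $\Gamma^+/K_0^+=\hat G$. We call $\Gamma^+$ the *twisted cover* at the given level.

**Lemma 3.2.** *The twisted cover satisfies (A1) and (A2).*

*Proof.* The group $K_0^+$ acts trivially on the quotients of a flag of length 2 in $\mathcal W$. It also acts trivially on the quotients of a flag of length $p$ in the linearization $(\mathcal M/O)\oplus O$ of each affine action. So it is torsion-free of class less than $p$. It is nontrivial by Lemma 3.1(b).

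If $\chi(y)\ne0$, then $y^p$ acts trivially on $\mathcal W$, and $y$ has no eigenvalue $1$ on $\mathcal M/O$. Hence $c(y^p)=(1+y+\dots+y^{p-1})c(y)=0$. This proves (A1).

Suppose that $x\notin K^+$ and $x^p\in(K_0^+)^p$. By density we may take $x\in\pi$. The image of $U=\langle x\rangle R$ in $\hat G$ is $\langle x\rangle\times T\cong\mathbb F_p^2$. Let $a,\chi'$ be its two coordinates, so that $a(x)=1$, $a|_R=0$, $\chi'(x)=0$ and $\chi'|_R=\chi$.

Some element $z$ of order $p$ in the central factor $E/p^hE$ lies outside $\langle x\rangle\times T$. Both characters extend to $\langle x\rangle\times T\times\langle z\rangle$, whose preimage contains $U$ with index $p$. So $\chi'\cup a=0$ on $U$, and $a$ lifts to a $\chi'$-twisted crossed homomorphism $u$.

On $R$ the map $u/\varpi$ is integral, so it defines a homomorphism $K_0^+\to O$. Its value at $x^p$ is $pu(x)/\varpi\notin pO$. This contradicts $x^p\in(K_0^+)^p$. ∎

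**Lemma 3.3.** *Form the twisted cover at level $h+1$. For $n\geq1$ let $\tilde R^+=\ker(F\to\Gamma_n^+)$. Let $c\in C^1(R_h,\mathcal M_h)$ be such that $dc$ has values in $O$. Then $y\mapsto c(y)\bmod p^n\mathcal M_h$ is a homomorphism*
$$\bar c:\tilde R^+\to O/p^n,$$
*and $c\mapsto\bar c$ is $F$-equivariant. Moreover $\bar c=0$ if $c\in\operatorname{im}P$, and $\bar c$ is divisible by $p$ if $c\in Z$.*

*Proof.* For $k\in K_0^+$ we have $(k-1)^p=0$ on $\mathcal W$, on $\mathcal M$, and on the linearized affine action defined by $c$. Also $p^n\mid\binom{p^n}{i}$ for $0<i<p$. So $\tilde R^+$ acts trivially modulo $p^n$ in all these actions. Therefore $c(y)\in O+p^n\mathcal M$, and $\bar c$ is a homomorphism. Equivariance follows from (3.2).

Clearly $\bar c=0$ for $c\in dC^0(R,O)$. The same holds on the image of $\nu$, because $W(y)-W(1)\in p^nO$ for all $W$. It holds on $Z^1(R,\mathcal I)$ by (3.1).

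If $c$ is a cocycle, its reduction to $\mathcal M/p\mathcal P_{p-1}=O/p$ is a homomorphism $R_h\to O/p$. This vanishes on $\tilde R^+$ by Lemma 3.1(a). ∎

We obtain an equivariant map
$$\rho:L_h\to\operatorname{Hom}(\tilde R^+,O/p^{n-1}),\qquad\rho(c)=\bar c/p.$$
Lift $\chi$ to $\tilde\chi\in Z^1(R_h,\mathbb Z_p)$. Its class in $L/\varpi L$ is invariant, and we again call it $\chi$. For $n\ge2$ put
$$\chi^+=\rho(\tilde\chi)\bmod\varpi.\tag{3.3}$$
This is an invariant character of $\tilde R^+$. It satisfies $\chi^+(r)=0$ and $\chi^+(y^p)=\chi(y)$ whenever $y$ maps to a rotation. So **(A3) holds for the twisted cover.**

## 4. Vanishing lemmas

In Sections 4 and 5 the tower comes from a stage of depth $h_0$.

A *system* is a sequence $(A_h)$ with transition maps $A_h\to A_{h+1}$, given for every such stage. It is *null* if for every $h$ there is $h'$, depending only on $p,h_0,h$, such that $A_h\to A_{h'}$ is zero. Subsystems, quotients and extensions of null systems are null. We write $\approx$ for isomorphism up to null kernels and cokernels.

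Transition maps of modules are equivariant, so their cohomology groups also form systems. An obstruction at a bounded level that lies in a null system vanishes at a larger bounded level.

**Lemma 4.1.** *Let $y$ be a rotation.*

*(a) $C_\Gamma(y)$ is finite cyclic and meets $K_0$ trivially.*

*(b) If $g$ commutes with $y$ in $\Gamma_{h+p}$, then $g\in C_\Gamma(y)K_0^{p^h}$.*

*(c) A subgroup of order $p$ in $G_{h+p}$ either maps trivially to $G_h$, or has image in $\Gamma_{h+p}$ generated by a rotation.*

*Proof.* By the Lazard correspondence $K_0$ is a Lie lattice, and $K_0^{p^m}$ consists of $p^m$th powers. Let $K_0=N_1\ge\dots\ge N_p=1$ be the isolators of its lower central series. By (A1), $1+y+\dots+y^{p-1}$ kills each lattice $N_i/N_{i+1}$. So $y-1$ is injective there, with cokernel killed by $p$.

(a) It follows that $D=C_\Gamma(y)$ meets $K_0$ trivially, so it embeds in $\Gamma_{h_0}$. By (A2), its only subgroup of order $p$ is $\langle y\rangle$. By (A3), the only subgroup of order $p$ in its central extension $\hat D$ by $T$ is $T$. So $\hat D$ is cyclic or generalized quaternion. In the second case $D$ would have several involutions. Hence $D$ is cyclic.

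(b) Suppose $k\in N_i\cap K_0^{p^m}$. By the statement about the cokernel, an element of $N_i\cap K_0^{p^{m-1}}$ conjugates $yk$ to $yk'$ with $k'\in N_{i+1}\cap K_0^{p^{m-1}}$. Apply this $p-1$ times to $gyg^{-1}$.

(c) The component in $E/p^{h+p}E$ dies at level $h$. If $x^p\in K_0^{p^{h+p}}$, then $x\in K$ by (A2). If $x$ is not a rotation, then $x\in K_0^{p^{h+p-1}}$. ∎

Let $\Sigma_h$ be the set of subgroups of $\Gamma_h$ generated by the image of a rotation, with the conjugation action. Define $J_h$ by
$$0\to\mathbb Z_p\to\operatorname{Fun}(\Sigma_h,\mathbb Z_p)\to J_h\to0,$$
and write $\partial$ for the connecting maps of this sequence. Call a system $A$ of $G_h$-modules *acyclic* if $H^n(G,J\otimes A)$ is null for all $n\ge1$. Tensor products of two $O$-modules are taken over $O$.

**Lemma 4.2.** *If each $A_h$ is a direct sum of modules induced from subgroups of order at most $p$, then $A$ is acyclic. So is its tensor product with any system.*

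*Proof.* The hypothesis is preserved by tensor products. By Shapiro's lemma, $H^n(G_{h+p},J\otimes A)$ is therefore detected on subgroups $C$ of order $p$. We show that classes coming from level $h$ vanish on each $C$.

This is clear if $C$ maps trivially to $G_h$. Otherwise, by Lemma 4.1, $C$ has a fixed point in $\Sigma_{h+p}$, and all its fixed points have the same image $s\in\Sigma_h$, namely the image of $C$.

As a $C$-module, $J_h$ is the module of functions vanishing at $s$. So $J_h\to J_{h+p}$ factors through the functions on $\Sigma_{h+p}\setminus\Sigma_{h+p}^C$. This is a free $C$-module, and the claim follows. ∎

Let $\mathfrak m_h$ be the kernel of the augmentation $\mathbb Z_p[R_h]\to\mathbb F_p$. Call a system $N$ of $\pi$-modules *tame* if, for some bounded $t$ and all $h$,
$$p^t(N_h)_{R_h}=0\quad\text{and}\quad\mathfrak m_h^tN_h\subset pN_h.$$
A system on which $R$ acts by $\zeta^{j\chi}$ with $p\nmid j$ is tame. The degree filtration shows that $\mathcal I$ and $\mathcal M$ are tame; for the constants in $\mathcal M$, note that $(k-1)(pW)$ is a unit multiple of $p$ in Lemma 3.1(b). Tensoring with a system of $G_h$-modules preserves tameness.

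**Lemma 4.3.** *If $N$ is tame, then $H^2(R,N)$ and $H^2(\pi,J\otimes N)$ are null. Also $H^2(R,O_\zeta)$ is null.*

*Proof.* Let $U'\le U\le\pi$ satisfy $R_h\le U$, $R_{h'}\le U'$ and $|R_h:R_h\cap U'|\ge p^{t^2}$. Join $U'R_h$ to $U'$ by a chain of subgroups of successive index $p$.

At each step the coset representatives can be chosen in $R_h$, so the transfer is multiplication by an element of $\mathfrak m_h$. The composite has image in $p^tN_h$. Hence $H^2(U,N_h)\to H^2(U',N_{h'})$ is zero.

Taking $U=R_h$ and $U'=R_{h'}$ proves the assertions about $H^2(R,-)$, since $|R_h:R_{h'}|\ge p^{2(h'-h)}$.

Now let $U'$ be the stabilizer of a point of $\Sigma_{h'}$, and $U$ the stabilizer of its image in $\Sigma_h$. By Lemma 4.1, and since $K_0\neq1$, the index $|R_h:R_h\cap U'|$ is at least $p^{h'-h-p}$. So $H^2(\pi,\operatorname{Fun}(\Sigma)\otimes N)$ is null by Shapiro's lemma. The group $H^2(\pi,J\otimes N)$ is a quotient of it. ∎

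**Lemma 4.4.** *(a) Let $A$ be a system of $O[G_h]$-modules and let $N$ be $\mathcal M$ or $\mathcal I$. Then*
$$H^1(G,A\otimes Z^1(R,N))\approx H^2(\pi,A\otimes N),$$
*and $A\otimes Z^1(R,N)$ is acyclic.*

*(b) If $A$ is a system of $O[\pi]$-modules on which $R$ acts by $\zeta^\chi$, then $A\otimes Z^1_\zeta$ is acyclic.*

*Proof.* The sequence $0\to Z^1\to C^1\to B^2\to0$ splits over $O$. By Lemma 4.3, $C^2_h$ maps into $B^2_{h'}$ for a uniform $h'$. So we may replace $B^2$ by $C^2$, up to null systems, after applying any functor.

The modules $A\otimes C^i$ are induced. This gives the formula for $H^1$ and shows that the higher cohomology is null. For acyclicity, replace $A$ by $J\otimes A$ and use Lemma 4.3. Part (b) is proved in the same way, using $A\otimes C^i_\zeta=C^i(R,A)$. ∎

**Lemma 4.5.** *For any system $A$ of $O[G_h]$-modules, $H^n(G,J\otimes A\otimes P)$ is null for $n\ge2$. If $\varpi A=0$, it is also null for $n=1$.*

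*Proof.* Only the summand $D^pZ^1_\zeta$ needs an argument. Let $s$ be the cyclic shift on $p$th tensor powers, and put $Y(V)=(V^{\otimes p})^{\langle s\rangle}$. Since $(p-1)!$ is a unit, $D^p$ is a natural summand of $Y$. So it suffices to treat $Y(Z^1_\zeta)$.

The lattice $Y(C^i_\zeta)$ has a basis indexed by cyclic words of length $p$ in a free $G$-set. The group $G$ permutes this basis up to scalars, with stabilizers of order at most $p$. So Lemma 4.2 applies to it.

The module $Y(C^1_\zeta)/Y(Z^1_\zeta)$ has a natural filtration. Its quotients are $Y(B^2_\zeta)$ and direct sums of tensor products having a factor $B^2_\zeta$. Replacing $B^2_\zeta$ by $C^2_\zeta$ shows that all of these are acyclic after tensoring with $A$. This proves the case $n\ge2$.

Now let $\varpi A=0$. Put $V=Z^1_\zeta/\varpi$ and $\mathsf N=1+s+\dots+s^{p-1}$. The map $v\mapsto v^{\otimes p}$ identifies $V$ with both Tate cohomology groups of $\langle s\rangle$ on $V^{\otimes p}$. So there are natural exact sequences
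$$0\to\operatorname{im}\mathsf N\to Y(V)\to V\to0,\qquad 0\to\ker\mathsf N\to V^{\otimes p}\to\operatorname{im}\mathsf N\to0,$$
$$0\to\operatorname{im}(s-1)\to\ker\mathsf N\to V\to0,\qquad 0\to Y(V)\to V^{\otimes p}\to\operatorname{im}(s-1)\to0.$$
Both $A\otimes V$ and $A\otimes V^{\otimes p}$ are acyclic by Lemma 4.4(b). So, up to null systems, $H^1(G,J\otimes A\otimes Y(V))$ is a quotient of $H^3(G,J\otimes A\otimes Y(V))$, which is null. ∎

Let $\bar L$ be the $\mathbb F_p[G]$-module $L/pL$. We forget its original $O$-structure and let $O$ act through $O/\varpi=\mathbb F_p$.

**Lemma 4.6.** *$H^1(G,\bar L\otimes Z)$ is null.*

*Proof.* By Lemma 4.4 we must show that $(\bar L\otimes\mathcal M)_\pi$ is null. The group $R$ acts trivially on the quotients of the degree filtration of $\mathcal M/\varpi$. Also $\bar L$ is a quotient of $Z/p$, which embeds in $Z^1(R,\mathcal M/p)$ with null cokernel. So it suffices to show that $(Z^1(R,\mathcal M/p)\otimes_{\mathbb F_p}A)_\pi$ is null for every system $A$ of $\mathbb F_p[G_h]$-modules.

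Let $c\in Z^1(R_h,\mathcal M_h/p)$. Let $a:R_h\to\mathbb F_p$ be the first $E$-coordinate divided by $p^h$. The obstruction to $c$ being a transfer from $\ker a$ lies in $H^2(R_h,I\otimes\mathcal M_h/p)$, where $I$ is the augmentation ideal of $\mathbb F_p[R_h/\ker a]$.

Let $R''\le R_h$ be the subgroup where the second $E$-coordinate is divisible by $p^{h'}$. By the transfer computation in Lemma 4.3, the obstruction dies on $R''$ for a uniform $h'>h$.

Since $R_{h'}\le R''\cap\ker a$, at level $h'$ we can write $c=(1+g+\dots+g^{p-1})c'$ with $g\in R_h$ and $c'$ a cocycle. The element $g$ acts trivially on $A_h$. So for $m\in A_h$, the class of $c\otimes m$ in the coinvariants is that of $pc'\otimes m=0$. ∎

## 5. Proof of Proposition 2.1

Write $\alpha=\alpha(\lambda)$ and $e=e(\chi)$. We pass to a larger bounded level whenever necessary.

### Step 1. A relative class

*There is $\alpha'\in H^2(G,J)$ with $\partial\alpha'=\alpha$ and $\alpha'\cup e=0$.*

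We work on $\Gamma_h$ and then inflate. By Lemma 4.1, the stabilizer of a point of $\Sigma_{h+p}$ maps into a cyclic subgroup $D\le\Gamma_h$ containing the corresponding rotation. Since $H^3(D,\mathbb Z_p)=0$, the class $\alpha$ dies in $H^3(\Gamma_{h+p},\operatorname{Fun}(\Sigma))$. So $\alpha=\partial\alpha_0'$ for some $\alpha_0'$.

By (A4), $\alpha'_0\cup e$ is the image of a class $\xi\in H^4(\Gamma_h,\operatorname{Fun}(\Sigma,\mathbb F_p))$. By (A3), $e$ restricts nontrivially to each $D$, so
$$H^4(D,\mathbb F_p)=H^2(D,\mathbb Z_p)\cup e.$$
By Shapiro's lemma, at level $h+p$ we therefore have $\xi=\xi'\cup e$, with $\xi'$ a class of degree 2 with coefficients in $\operatorname{Fun}(\Sigma,\mathbb Z_p)$. Subtract the image of $\xi'$ from $\alpha_0'$.

### Step 2. A complex in which the constants are divisible

Consider the $\hat G$-lattice
$$S=\{(f,x)\in\varpi^{-1}C^0_\zeta\oplus O\ \mid\ f(v)-x/\varpi\in O\text{ for all }v\in\pi\},$$
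with trivial action on $x$. Choose $\sigma\in C^0_\zeta$ whose values are powers of $\zeta$. Then $(\sigma/\varpi,1)\in S$, so there is an exact sequence $0\to C^0_\zeta\to S\to O\to0$.

Write $f^p$ for the function $v\mapsto f(v)^p$. Define $D^pS\to P$ by
$$(f,x)^{\otimes p}\longmapsto\Bigl(f^p-(x/\varpi)^p,\ \ (df)^{\otimes p},\ \ \nu\bigl((df)^{\otimes p}\bigr)-d(f^p)\Bigr).\tag{5.1}$$
The first component has integral coefficients: expand in powers of $f-x/\varpi$ and use $\varpi^{p-1}\mid p$. The third component is the coboundary of $v\mapsto(f(v)-f)^p-f(v)^p$, computed in $\mathcal P[1/p]$. So it has values in $\mathcal I$.

The map (5.1) is equivariant, and its composite with $P\to Z$ is zero. Put $Q=(D^pS)_T$. We obtain a complex of $G$-modules in degrees $0,1,2$,
$$\mathcal K=[\,Q\to P\to Z\,],$$
with a map $\mathcal K\to L[-2]$. There is also a surjection $Q\to O$ given by $(f,x)^{\otimes p}\mapsto x^p$.

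### Step 3. Lifting $\alpha'$

*The class $\alpha'$ lifts to $H^2(G,J\otimes\mathcal K)$.*

Let $N=\ker(D^pS\to O)$. It has a filtration with quotients $D^jC^0_\zeta$ for $1\le j\le p$, with $j=p$ at the bottom. For $j<p$ the group $T$ acts on the quotient by a nontrivial scalar, so $H_1(T,-)$ vanishes on it.

Hence $N_T$ has a filtration with quotients $D^pC^0_\zeta$ and $(D^jC^0_\zeta)/\varpi$ for $0<j<p$. The latter are free $\mathbb F_p[G]$-modules. By Lemma 4.2, $N_T$ is acyclic. It maps onto $N'=\ker(Q\to O)$.

Let $I$ and $\hat I$ be the augmentation ideals of $\mathbb Z_p[G]$ and $\mathbb Z_p[\hat G]$. The standard exact sequence
$$0\to T\to\hat I_T\to\mathbb Z_p[G]\to\mathbb Z_p\to0$$
represents $\pm e$ (see [5]). Since $\alpha'\cup e=0$, the boundary of $\alpha'$ in $H^3(G,J\otimes I)$ lifts to $H^3(G,J\otimes\hat I_T)$.

An element of $D^pS$ lying over $1$ gives compatible maps $\mathbb Z_p[G]\to Q$ and $\hat I_T\to N_T$. So the obstruction in $H^3(G,J\otimes N')$ to lifting $\alpha'$ to $J\otimes Q$ comes from $H^3(G,J\otimes N_T)$, which is null.

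The remaining obstructions to lifting to $J\otimes\mathcal K$ lie in $H^2(G,J\otimes P)$ and $H^1(G,J\otimes Z)$. These are null by Lemmas 4.5 and 4.4. This proves the claim.

Fix a lift $\kappa'$. Let $b'\in H^0(G,J\otimes L)$ be its image, and put
$$b=\partial b'\in H^1(G,L).$$

### Step 4. Division by $\varpi^p$

*After changing the sign of $b'$ if necessary, there is a bounded $c$ with*
$$p^c(\delta\lambda'-\varpi^pb)=0\quad\text{in }H^1(G,L^\sharp).\tag{5.2}$$

Consider the complexes
$$\mathcal L=[\,O\to C^0(R,O)\to C^1(R,O)\,],\qquad\mathcal K^\sharp=[\,Q\to P\to C^1(R,\mathcal M)\,].$$
The element $-(0,\varpi)^{\otimes p}\in Q$ is invariant, and (5.1) sends it to $(1,0,0)$. Together with the inclusions in degrees 1 and 2, it defines a map $j:\mathcal L\to\mathcal K^\sharp$. In degree 0, the composite $O\to Q\to O$ is multiplication by $-\varpi^p$.

Regard $\alpha$ as a class in $H^3(G,\mathcal L)\cong H^3(G,O)$. Then $j\alpha+\varpi^p\partial\kappa'$ maps to zero in $H^3(G,O)$. So it comes from
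$$H^3\bigl(G,[N'\to P\to C^1(R,\mathcal M)]\bigr).$$
This group has bounded exponent, for the following reasons.

- The module $N'$ is the quotient of $N_T$ by the image of $H_1(T,O)=O/p$. The positive-degree cohomology of each filtration quotient of $N_T$ is killed by $p$.
- For a tame lattice $A$, the group $H^2(G,Z^1(R,A))=H^1(G,B^2(R,A))$ is a quotient of $H^2(R,A)^G$. This handles $Z^1(R,\mathcal I)$ and $(Z^1_\zeta)^{\otimes p}=Z^1(R,(Z^1_\zeta)^{\otimes(p-1)})$. Multiplication by $p!$ on $D^pZ^1_\zeta$ factors through the latter.
- The modules $C^0(R,O)$ and $C^1(R,\mathcal M)$ are induced.

Applying $\mathcal K^\sharp\to L^\sharp[-2]$ gives (5.2).

### Step 5. The cup product condition is reproduced

*At a bounded level,*
$$b\otimes\chi=0\quad\text{in }H^1\bigl(G,\ L/p\otimes_{\mathbb F_p}L/\varpi\bigr).\tag{5.3}$$

Consider
$$\mathcal L_0=[\,O\to C^0(R,O)\to Z^1(R,O)\,],\qquad\mathcal K_0=[\,D^pC^0_\zeta\to P\to Z\,].$$
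Modulo $\varpi$ the function $\sigma$ is constant, so $\sigma^{\otimes p}$ is invariant modulo $\varpi$. Its image under (5.1) is congruent to $(1,0,0)$. Indeed, its last two components are $\varpi^p$ times those of $(\sigma/\varpi,1)^{\otimes p}$. Thus $1\mapsto\sigma^{\otimes p}$ and the inclusions define a map $\mathcal L_0/\varpi\to\mathcal K_0/\varpi$.

The complex $\mathcal L_0/\varpi$ is quasi-isomorphic to $H^1(R,\mathbb F_p)[-2]$. So $b'\otimes\chi$ defines a class in $H^2(G,J\otimes\bar L\otimes\mathcal L_0)$, and hence in $H^2(G,J\otimes\bar L\otimes\mathcal K_0)$.

The systems $H^2(G,J\otimes\bar L\otimes D^pC^0_\zeta)$ and $H^1(G,J\otimes\bar L\otimes P)$ are null by Lemmas 4.2 and 4.5. So at a bounded level this class comes from $H^0(G,J\otimes\bar L\otimes Z)$.

Applying $\partial$, we see that $b\otimes\chi\in H^1(G,\bar L\otimes L)$ comes from $H^1(G,\bar L\otimes Z)$. That system is null by Lemma 4.6. This proves (5.3).

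### Step 6. The new stage

Fix a bounded level $h$ at which (5.2) and (5.3) hold. Represent $b$ by a cocycle and $\lambda'$ by an element of $C^1(R,\mathbb Q_p)$. Choose $\Psi\in C^1(R,\mathcal M)$ with
$$p^c(\delta\lambda'-\varpi^pb)=\delta\Psi\quad\text{as cocycles }G\to L^\sharp.\tag{5.4}$$

Since $\lambda$ is invariant, $d\lambda'=\lambda'(r)+\eta$, where $\eta$ is a $\mathbb Z_p$-valued 2-cochain vanishing on the face $r$. Applying $d$ to (5.4) shows that $p^c\eta-d\Psi$ lies in $C^2(\pi,\mathcal M)$.

The group $H^2(\pi,\mathcal M)$ has bounded exponent. So we may multiply (5.4) by a bounded power of $p$, and add an invariant cochain to $\Psi$, to arrange that $d\Psi=p^c\eta$.

Form the twisted cover at level $h+1$, and take the depth to be $n=c+4$. Lemma 3.3 applies to $\Psi$, and $\bar\Psi(r)=0$.

The group $O/\varpi^p$ has exponent $p^2$, and $1$ has order $p^2$ in it. So there is a $\mathbb Z_p$-linear map $\tau:O\to\mathbb Z_p$ with $\tau(1)=1$ and $\tau(\varpi^pO)\subset p^2\mathbb Z_p$. Put $\tau_2(x)=p^{-2}\tau(\varpi^px)$, and define
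$$\Lambda=p^{-3}\bigl(\lambda'-p^{-c}\tau\bar\Psi\bigr):\tilde R^+\to\mathbb Q_p/p\mathbb Z_p.$$
By (5.4) and Lemma 3.3,
$$\delta\Lambda=p^{-3}\tau(\varpi^p\bar b)=\tau_2\rho(b)\pmod p.\tag{5.5}$$
The right side is integral. Hence $\lambda^+=\Lambda\bmod\mathbb Z_p$ is invariant, and $p^3\lambda^+(r)=\lambda(r)$.

Define $\chi^+$ by (3.3). Axioms (A1)–(A3) were proved in Section 3. For (A4), lift $\Lambda$ to a homomorphism $\tilde R^+\to\mathbb Q_p$. Apply $\tau_2\rho\otimes\rho$ to (5.3) and inflate to $\Gamma_n^+$. By (5.5) and (2.1), we get $\alpha(\lambda^+)\cup e(\chi^+)=0$.

This proves Proposition 2.1, with level $h+1$. ∎

## 6. Proof of the Theorem

We first construct a character $\chi$ with which to start. For a group $R$ write $\Phi(R)=R^p[R,R]$.

**Lemma 6.1.** *Let $G\ne1$ be a finite $p$-group. There are a surjection $G'\to G$ of finite $p$-groups, with kernel of exponent dividing $p^2$, and a central extension $\hat G'$ of $G'$ by $T=\mathbb F_p$, with the following property. If $x\in\hat G'$ has image of order $m>1$ in $G$, then $x^{mp^2}$ generates $T$.*

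*Proof.* Write $G=F/R$ with $F$ free of finite rank, and put $V=R/\Phi(R)$. A $p$-group that stabilizes a line over $\mathbb F_p$ fixes it pointwise. So there is a $G$-invariant function $\varphi:V\to\mathbb F_p$ that is linear and nonzero on every line.

We construct a homomorphism $\mu:R^{p^2}\to\mathbb F_p$ with
$$\mu(k^{p^2})=\varphi(\bar k)\qquad(k\in R).$$

Fix a line $\ell$ and extend $\varphi|_\ell$ to a linear form $a$ on $V$. Since $R$ is free, there is a homomorphism $R\to\mathbb F_p[V]\rtimes V$, $k\mapsto(u(k),\bar k)$, such that the coefficients $u_w(k)$ of $u(k)$ have sum $a(\bar k)$. Each $u_w$ is a homomorphism on the free group $\Phi(R)$.

For each coset $\{w_1,\dots,w_p\}$ of $\ell$, choose a homomorphism $\Phi(R)\to UT_{p+1}(\mathbb F_p)$ with superdiagonal $(u_{w_1},\dots,u_{w_p})$. The $p$th power of such a matrix is central, and its corner entry is the product of the superdiagonal entries. Summing corner entries gives a homomorphism $\mu_\ell:\Phi(R)^p\to\mathbb F_p$ with
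$$\mu_\ell(y^p)=\sum_{C\in V/\ell}\ \prod_{w\in C}u_w(y).$$

Take $y=k^p$. Then $u(y)$ is the sum of the translates of $u(k)$ by $0,\bar k,\dots,(p-1)\bar k$. There are three cases.

- If $\bar k=0$, then $u(y)=0$.
- If $\bar k\notin\ell$, the terms of the sum come in groups of $p$ equal ones, so the sum is $0$.
- If $0\ne\bar k\in\ell$, the sum is $\sum_C\bigl(\sum_{w\in C}u_w(k)\bigr)^p=a(\bar k)$.

So $\mu=\sum_\ell\mu_\ell$ is as required. It is $F$-invariant on $R^{p^2}$ because its values on the generators $k^{p^2}$ are.

Let $N$ be the intersection of the $F$-conjugates of the kernels of our unitriangular representations. It has $p$-power index in $F$. Extend $\mu$ by zero on $N$ to an invariant character $\chi$ of $R'=R^{p^2}N$. Put $G'=F/R'$ and $\hat G'=F/\ker\chi$.

Let $x\in F$ have order $m>1$ in $G$. The map $\langle x\rangle R\to\mathbb Z/m$ sending $x$ to $1$ lifts to a homomorphism $\theta$ to $\mathbb Z$. Then $\theta/m$ is integral on $R$, and its value at $x^m$ is prime to $p$. So $x^m\notin\Phi(R)$, and $\chi(x^{mp^2})\ne0$. ∎

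**Proposition 6.2.** *For each $k$ there is $B=B(p,k)$ with the following property. For every finite $p$-group $G$ with $\exp M(G)\ge p^5$, there is a finite $p$-group $G^*$ with*
$$\exp G^*\le\max\{p^{k+3}\exp G,\ B\},\qquad\exp M(G^*)\ge p^{3k-4}\exp M(G).$$

*Proof.* Choose $\gamma\in M(G)$ and $\omega\in H^2(G,\mathbb Q_p/\mathbb Z_p)$ such that $\omega(\gamma)$ has order $\exp M(G)$. Take $\hat G'$ from Lemma 6.1. The kernel of $\hat G'\to G$ has exponent dividing $p^3$. By the five-term sequence, $p^3\gamma$ lifts to $H_2(\hat G',\mathbb Z)$.

Represent this lift by a homomorphism from a surface group $\pi$ to $\hat G'$, and add handles to make it surjective. The extension defines $\chi$ on $\ker(\pi\to G')$. Let $\lambda$ represent the inflation of $p\omega$ to $G'$. Then $\lambda(r)$ has order $p^{-4}\exp M(G)>1$.

Form the constant tower on $G'$ and its twisted cover at level 2. Use the restriction of $\lambda$, and the character (3.3) with $h=1$ and $n=2$. This is a stage $\Gamma^{(0)}$ of depth 2. Axioms (A1)–(A3) hold by Section 3, and (A4) holds because $\alpha(\lambda)$ is divisible by $p$.

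Apply Proposition 2.1 $k$ times to obtain stages $\Gamma^{(1)},\dots,\Gamma^{(k)}$. All levels and depths that occur are at most some $h_*=h_*(p,k)$. Let $G^*$ be the finite quotient of $\Gamma^{(k)}$ at its depth. The final value $\lambda(r)$ has order $p^{3k-4}\exp M(G)$, which gives the second inequality.

For the first inequality, note that the kernel of $G^*\to G$ has exponent bounded in terms of $p$ and $k$. Let $x$ be an element of the final surface group, and let $m$ be the order of its image in $G$. If $m<p^{h_*}$, the order of $x$ in $G^*$ is at most some $B(p,k)$.

If $m\ge p^{h_*}$, then $x^m$ is trivial in all the factors $E/p^hE$ that were introduced. By Lemma 6.1, $x^{mp^2}$ maps to a rotation in $\Gamma^{(0)}$. By (A1), (A3) and induction, $x^{mp^{2+j}}$ maps to a rotation in $\Gamma^{(j)}$ for each $j\le k$. Hence $x^{mp^{k+3}}=1$ in $G^*$. ∎

**Lemma 6.3.** *For every finite $p$-group $G$ there is a finite $p$-group $G^\circ$ with $\exp G^\circ\le p\exp G$ and $\exp B_0(G^\circ)\ge p^{-1}\exp M(G)$.*

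*Proof.* Write $G=F/R$ with $F$ free of finite rank, and put $G^\circ=F/\Phi(R)$. By the five-term sequence, the image of $M(G^\circ)\to M(G)$ contains $pM(G)$. It suffices to show that this map kills the classes of commuting pairs.

Let $x,y\in F$ commute in $G^\circ$. Suppose that their images in $G$ generate a noncyclic group. Then there is a surjection $\langle x,y\rangle R\to\mathbb F_p^2$ killing $R$. Since its source is free, it lifts to a nonabelian group of order $p^3$. The lift kills $\Phi(R)$ but not $[x,y]$, a contradiction.

So every commuting pair has cyclic image in $G$, and its class maps to zero. ∎

*Proof of the Theorem.* Choose $k\ge2$ with $\beta=(3k-4)/(k+3)>3-\varepsilon$. Choose a power $q_0$ of $p$ with $q_0\ge\max\{B(p,k),p^5\}$.

Start with $G^{[0]}=(\mathbb Z/q_0)^2$, whose multiplier is $\mathbb Z/q_0$, and iterate Proposition 6.2. This gives groups $G^{[i]}$ with
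$$\exp G^{[i]}\le q_0\,p^{i(k+3)},\qquad\exp M(G^{[i]})\ge q_0\,p^{i(3k-4)}.$$
Given a large power $q$ of $p$, take the largest $i$ with $pq_0p^{i(k+3)}\le q$, and put $G=(G^{[i]})^\circ\times\mathbb Z/q$. Then $\exp G=q$.

The group $B_0((G^{[i]})^\circ)$ is a direct summand of $B_0(G)$. So $\exp B_0(G)\ge Cq^\beta$, where $C>0$ depends only on $p$ and $k$. This exceeds $q^{3-\varepsilon}$ for large $q$. ∎
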